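\documentclass[12pt]{article}
\usepackage{a4}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cl}[theorem]{Claim}
\numberwithin{equation}{section}

\newcommand{\R}{{\bf R}}
\newcommand{\Z}{{\bf Z}}
\newcommand{\eps}{\varepsilon}
\newcommand{\proof}{\noindent{\bf Proof.} }
\newcommand{\done}{\hfill$\Box$\medskip}

\title{Jarn\'{\i}k's problem for smooth convex curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
How many lattice points can lie on the $N$-fold dilate of a smooth strictly convex curve?
We show that four derivatives give the bound $N^{1/2+\eps}$, whose exponent is best possible,
and that three derivatives give $N^{4/7+\eps}$, in place of Swinnerton-Dyer's $N^{3/5+\eps}$.
The same method shows that the gaps between squarefree numbers near $N$ are $O(N^{2/11+\eps})$.
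\end{abstract}

\section{Introduction}

How many points of $\Z^2$ can a strictly convex curve contain? Jarn\'{\i}k~\cite{jar} showed in
1926 that the maximum over curves of length $N$ has order $N^{2/3}$. His extremal curves pass
through the vertices of a convex lattice polygon of minimal perimeter. These polygons are well
understood: B\'ar\'any and Enriquez~\cite{be} found their asymptotic perimeter and their limit
shape for every norm, symmetric or not. In this paper we ask what becomes of the exponent $2/3$
when the curve is required to be smooth.

A {\sl strictly convex arc} is a compact arc on the boundary of a plane convex set that contains
no line segment. It is of class $C^r$ if it has a regular $C^r$ parametrization; its curvature
is allowed to vanish. Swinnerton-Dyer~\cite{sd} proved in 1974 that
$|N\Gamma\cap\Z^2|\ll N^{3/5+\eps}$ for a fixed strictly convex arc $\Gamma$ of class $C^3$.
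Schmidt~\cite{sch} gave a uniform version of this bound and conjectured that $3/5$ can be
replaced by $1/2$. The parabola shows that no smaller exponent is possible.

Bombieri and Pila~\cite{bp} proved the bound $N^{1/2+\eps}$ for arcs of class $C^\infty$. For
arcs of class $C^r$ their exponent tends to $1/2$ as $r\to\infty$, and it drops below $3/5$ only
when $r$ is several hundred. Pila~\cite{pi} reached $1/2$ with $104$ derivatives and an additional
non-vanishing hypothesis, and Huxley~\cite{hu} has intermediate results under hypotheses of a
similar kind. As far as we know, $3/5$ has remained the best exponent for the classes $C^3$ and
$C^4$, and no finite order of smoothness was known to give $1/2$ for all strictly convex arcs.
We prove the following.

\begin{theorem}\label{th:main}
Let $\Gamma$ be a strictly convex arc and let $N\ge2$. Then
\[
|N\Gamma\cap\Z^2|\ll_\Gamma
\begin{cases}
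N^{1/2}(\log N)^5&\mbox{if $\Gamma$ is of class $C^4$,}\\
N^{4/7}(\log N)^5&\mbox{if $\Gamma$ is of class $C^3$.}
\end{cases}
\]
\end{theorem}

This determines the exponent for every class $C^r$ with $r\ge4$. Both exponents in the theorem are
values of $4/(r+4)$, which at $r=2$ is Jarn\'{\i}k's $2/3$. Schmidt's conjecture itself, with only
three derivatives, is not settled here.

The proof is a form of the determinant method of~\cite{bp}, applied to points near a curve as in
Heath-Brown~\cite{hb}. In that method a determinant is shown to vanish, the points then lie on an
auxiliary algebraic curve, and one still has to count them there. We instead choose the determinant
so that it cannot vanish, and estimate it using two {\sl real} polynomials that are small on the
points and have coprime leading forms. No auxiliary curve appears. The underlying idea, comparing
an integer determinant with Chebyshev constants, goes back to Fekete~\cite{fe}, and the reduction
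of a monomial modulo lower ones is that of Zaharjuta~\cite{za}. For circles, the scale $N^{1/2}$ was
reached by Cilleruelo and C\'ordoba~\cite{cc}. The exponents $4/7$ and $1/2$ also occur as running
times of heuristic lattice reduction algorithms that search for integer points near a
curve~\cite{slz,st}.

\section{Results and notations}

Our second result is uniform in the curve.

\begin{theorem}\label{th:unif}
Let $r\in\{3,4\}$ and $N\ge2$. Let $f$ be a strictly convex function on an interval, with graph
contained in a square of side $N$. Suppose $f^{(r-1)}$ exists and is monotone. Then the graph
contains $\ll N^{4/(r+4)}(\log N)^4$ lattice points, with an absolute implied constant.
\end{theorem}

In particular the bound holds whenever $f\in C^r$ and $f^{(r)}$ does not vanish, since the graph
then splits into at most three strictly convex or concave pieces. For $r=3$ this is the setting
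of Schmidt's theorem, where the exponent was $3/5$. For $r=4$ we get the exponent he conjectured.

The method applies equally to points close to a curve.

\begin{theorem}\label{th:near}
Let $f\in C^4[0,1]$ with $f''>0$, and let $N\ge2$ and $0\le\delta\le N^{-1/3}$. The number of
$(x,y)\in\Z^2$ with $0\le x\le N$ and $|y-Nf(x/N)|\le\delta$ is
\[
\ll_f \big(N^{1/2}+N^{3/4}\delta^{1/4}\big)(\log N)^3 .
\]
If $\delta\le1/N$, then $\ll_f(\log N)^2$ of these points have $x$ in any given interval of length
$N^{1/2}$.
\end{theorem}

A classical use of such estimates is to find squarefree numbers in short intervals. Filaseta and
Trifonov~\cite{ft} proved in 1992 that $(N,N+h]$ contains one when $h$ is a large multiple of
$N^{1/5}\log N$. The only later improvement of the exponent that we know of is due to
Pandey~\cite{pa}, who replaced $1/5$ by $1/5-\eta$ for some small $\eta>0$.

\begin{theorem}\label{th:sqf}
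For $N\ge2$ and $0<h\le N^{3/11}$, the number of squarefree integers in $(N,N+h]$ is
\[
\frac6{\pi^2}\,h+O\big(N^{2/11}(\log N)^4\big).
\]
Hence the gap between consecutive squarefree numbers near $N$ is $\ll N^{2/11}(\log N)^4$.
\end{theorem}

We write $A\ll A'$ or $A=O(A')$ if $|A|\le CA'$ for a constant $C$, and $A\asymp A'$ if both
$A\ll A'$ and $A'\ll A$. When these symbols occur among the hypotheses of a statement, the
constants in its conclusion may depend on those in the hypotheses. For $a,b>0$ and $c\in\R$ put
\[
B(a,b,c)=\big|\{(k,l)\in\Z^2:\ |k|\le a,\ |l-ck|\le b\}\big| .
\]
This is the number of lattice points in a centred box of slope $c$.

All four theorems are proved in the same three steps:
\begin{itemize}
\item a set of lattice points on which two suitable real polynomials are small is at most
$(\log N)^2$ times larger than the set of lattice points in a centred box (Section~\ref{sec:key});
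\item on a short arc of the curve such polynomials can be written down, and the box is much smaller
than the convex hull of the arc (Sections~\ref{sec:arc} and~\ref{sec:sqf});
\item the box turns as the arc moves along the curve, so on average it contains very few lattice
points (Sections~\ref{sec:aux} and~\ref{sec:main}).
\end{itemize}

\section{Auxiliary lemmas}\label{sec:aux}

The first claim is standard.

\begin{cl}\label{cl:basis}
Let $\|\cdot\|$ be a Euclidean norm on $\R^2$. There is a basis $z_1,z_2$ of $\Z^2$ such that every
$z=u_1z_1+u_2z_2\in\R^2$ satisfies $|u_i|\le2\|z\|/\|z_i\|$ for $i=1,2$. For every $R>0$, with
absolute constants,
\[
\big|\{z\in\Z^2:\|z\|\le R\}\big|\asymp\Big(1+\frac R{\|z_1\|}\Big)\Big(1+\frac R{\|z_2\|}\Big).
\]
\end{cl}

\proof Take a reduced basis in the sense of Lagrange and Gauss. The angle between $z_1$ and $z_2$
lies in $[\pi/3,2\pi/3]$, which gives the bound on $u_i$, and with it the upper estimate for the
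count. For the lower estimate use the points with $|u_i|\le R/(2\|z_i\|)$. \done

It follows that multiplying $a$ and $b$ by constants changes $B(a,b,c)$ by a bounded factor. We use
this without further comment.

\begin{lemma}\label{l:turn}
Let $a\ge1$, $0<b\ll1$ and $\gamma>0$ with $\gamma a\ll b$. Let $c_1,\dots,c_m$ be real numbers
whose mutual distances are $\gg\gamma$.
\begin{enumerate}
\item[(i)] A vector $(k,l)$ with $k\ne0$ is counted in $B(a,b,c_j)$ for $\ll b/(\gamma|k|)$ values
of $j$.
\item[(ii)] If all the $c_j$ lie in an interval of length $R$, then
\[
\sum_{j=1}^m B(a,b,c_j)\ll m+\frac b\gamma\,(\log 2a+Ra).
\]
\end{enumerate}
\end{lemma}

\proof If $(k,l)$ is counted, then $|k|\le a$ and $c_j$ is within $b/|k|$ of $l/k$. This happens for
$\ll1+b/(\gamma|k|)$ values of $j$, and the second term dominates because $\gamma a\ll b$. This
proves (i). In (ii) the vectors with $k=0$ contribute $O(m)$. For each $k\ne0$ only $O(1+R|k|)$
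values of $l$ occur. Now sum (i) over these vectors. \done

\section{Two small polynomials}\label{sec:key}

Fix positive integers $p$ and $q$, and give the monomial $x^iy^j$ the {\sl weight} $qi+pj$. Thus
$x^p$ and $y^q$ both have weight $pq$. The weight of a polynomial is the largest weight of its
monomials, and its {\sl top form} is the sum of its terms of that weight. For convex curves only
the case $p=q=1$ is needed, where weight is the usual degree.

\begin{lemma}\label{l:key}
Let $p,q,e$ be positive integers. Let $\varphi_1,\varphi_2$ be linearly independent real linear
forms on $\R^2$, and put $\Phi_i=\varphi_i(x^p,y^q)$. Suppose $F,G\in\R[x,y]$ have top forms
$\Phi_1^e$ and $\Phi_2$, respectively. Let $X\ge2$, and let $S\subset\Z^2$ be a set on which
\[
|F|\le1,\qquad |G|\le1,\qquad |x|,\,|y|,\,|\Phi_1|\le X .
\]
Then
\[
|S|\ll_{p,q,e}(\log X)^2\,\big|\{z\in\Z^2:\ |\varphi_1(z)|\le1,\ |\varphi_2(z)|\le1\}\big| .
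\]
\end{lemma}

Nothing is assumed about the lower coefficients of $F$ and $G$. They may be irrational and
arbitrarily large.
\medskip

\proof {\bf Step 1.} We pass to residue classes. Apply Claim~\ref{cl:basis} to the norm
$\|z\|^2=\varphi_1(z)^2+\varphi_2(z)^2$. The coordinates $u_1,u_2$ are independent linear forms
with integer coefficients, and
\[
u_i=\alpha_i\varphi_1+\beta_i\varphi_2\qquad\mbox{with}\qquad|\alpha_i|+|\beta_i|\le3/\|z_i\| .
\]
Let $m_i=\lceil6/\|z_i\|\rceil$. By the same claim, $m_1m_2$ is at most a constant times the number
of lattice points in the box $|\varphi_1|,|\varphi_2|\le1$. Split $S$ into $m_1m_2$ classes according
to the residues of $u_i(x^p,y^q)$ modulo $m_i$, $i=1,2$. It is enough to show that every class $S'$
has $k:=|S'|\ll(\log X)^2$.

Let $r_1,r_2$ be the residues that define $S'$, and put
\[
w_i=\big(u_i(x^p,y^q)-r_i\big)/m_i .
\]
The polynomial $w_i$ takes integer values on $S'$. Its top form is a linear combination of $\Phi_1$
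and $\Phi_2$ whose coefficients have absolute values summing to at most $1/2$.

\smallskip
{\bf Step 2.} We construct a non-zero determinant. Consider the polynomials
\begin{equation}\label{eq:family}
\psi=x^my^nw_1^iw_2^j,\qquad 0\le m<p,\quad0\le n<q,\quad i,j\ge0 .
\end{equation}
They take integer values on $S'$. Their top forms make up a basis of $\R[x,y]$, because the top
forms of $w_1,w_2$ span the same plane as $x^p,y^q$. Consequently, for every $d$, those of weight
less than $d$ span all polynomials of weight less than $d$.

Go through the polynomials (\ref{eq:family}) in order of non-decreasing weight. Keep a polynomial
if its vector of values on $S'$ is linearly independent of the vectors of those kept earlier. Every
function on $S'$ is the restriction of a polynomial, so exactly $k$ polynomials
$\psi_1,\dots,\psi_k$ are kept. The determinant $\Delta$ whose columns are their vectors of values
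is a non-zero integer.

Moreover, the vector of values of any real polynomial of weight less than that of $\psi_\nu$ is a
linear combination of the columns preceding the $\nu$-th. Hence $\Delta$ does not change if every
$\psi_\nu$ is replaced by a real polynomial with the same top form.

\smallskip
{\bf Step 3.} We estimate the columns. The top form of the polynomial $\psi$ in (\ref{eq:family}) is
\[
x^my^n\sum_{h=0}^{i+j}\gamma_h\,\Phi_1^h\,\Phi_2^{i+j-h},\qquad\mbox{where}\quad
\sum_h|\gamma_h|\le2^{-(i+j)} .
\]
This is also the top form of
\[
\psi^*=x^my^n\sum_{h=0}^{i+j}\gamma_h\,\Phi_1^{h-e\lfloor h/e\rfloor}\,F^{\lfloor h/e\rfloor}\,G^{i+j-h},
\]
and $|\psi^*|\le X^{p+q+e}\,2^{-(i+j)}$ on $S'$.

Let $s=\lfloor\sqrt{k/(2pq)}\rfloor$. At most $pqs^2\le k/2$ of the polynomials (\ref{eq:family})
have $i+j<s$. So at least $k/2$ of $\psi_1,\dots,\psi_k$ have $i+j\ge s$. Replacing each $\psi_\nu$ by
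$\psi_\nu^*$ and using Hadamard's inequality, we get
\[
1\le|\Delta|\le k^{k/2}\,X^{(p+q+e)k}\,2^{-sk/2}.
\]
Thus $s\le\log_2k+2(p+q+e)\log_2X$, and $k\ll(\log X)^2$ follows. \done

\section{Bounding the number of points on a short arc}\label{sec:arc}

The next lemma compares a thin strip around an arc of horizontal length $L$ with a box that has
the height of the arc but length only $a$.

\begin{lemma}\label{l:arc}
Let $N\ge2$, $1\le a\le L\ll N$, $\kappa>0$, and let $x_0,y_0,\sigma,\beta$ be real numbers with
$|\beta|L^2\ll\kappa a$. Let $S$ be a set of lattice points in a square of side $O(N)$. Suppose that
every $(x,y)\in S$ satisfies, with $\xi=x-x_0$,
\[
|\xi|\le L,\qquad y=y_0+\sigma\xi+\kappa\xi^2+\beta\xi^3+O(\kappa a^2).
\]
Then $|S|\ll(\log N)^2\,B(a,\kappa L^2,\sigma)$.
\end{lemma}

\proof After a lattice translation we may assume $0\in S$. Define the affine functions
\[
\eta=y-y_0-\sigma\xi,\qquad\zeta=\xi+\frac{\beta}{2\kappa^2}\,\eta .
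\]
On $S$ we have $\eta=\kappa\xi^2+O(\kappa aL)$. Hence $\eta=O(\kappa L^2)$ and $\zeta-\xi=O(a)$, and
\[
\zeta^2=\xi^2+\frac\beta{\kappa^2}\,\xi\eta+O(a^2)=\xi^2+\frac\beta\kappa\,\xi^3+O(a^2)
=\frac\eta\kappa+O(a^2).
\]
So, for a large constant $C$, the polynomials
\[
F=\frac{\zeta^2-\eta/\kappa}{(Ca)^2},\qquad G=\frac\eta{C\kappa L^2}
\]
are at most $1$ in absolute value on $S$. Let $\varphi_1$ and $\varphi_2$ be the linear parts of
$\zeta/(Ca)$ and of $G$. They are independent, and the top forms of $F$ and $G$ for $p=q=1$ are
$\varphi_1^2$ and $\varphi_2$. Since $0\in S$, we have $|x|,|y|,|\varphi_1|\ll N$ on $S$. Thus
Lemma~\ref{l:key} applies with $e=2$ and $X\asymp N$.

Finally, if $|\varphi_1|\le1$ and $|\varphi_2|\le1$ at $(k,l)$, then $|l-\sigma k|\ll\kappa L^2$ and
$|k|\ll a+|\beta|L^2/\kappa\ll a$. \done

We can now treat arcs on which the second derivative has constant order of magnitude.

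\begin{prop}\label{p:regular}
Let $r\in\{3,4\}$ and $N\ge2$. Let $g$ be of class $C^{r-1}$ on a compact interval $J$ of length
$\ell$, with graph in a square of side $O(N)$. Suppose that $g''\asymp\kappa$ on $J$ for some
$\kappa>0$, and that the total variation of $g^{(r-1)}$ on $J$ is $\ll\kappa\ell^{3-r}$. Then the graph
contains $\ll N^{4/(r+4)}(\log N)^2$ lattice points.
\end{prop}

\proof Put $t=N^{-4/(r+4)}$, so that
\begin{equation}\label{eq:t}
N^2t^{2+r/2}=1\qquad\mbox{and}\qquad Nt^2\le1 .
\end{equation}
We have $\ell\ll N$. Taking the second difference of $g$ at the ends and the midpoint of $J$ gives
$\kappa\ell^2\ll N$. When $r=4$, the mean value theorem and the bound on the variation give
$|g'''|\ll\kappa/\ell$.

Cut $J$ into $O(1/t)$ intervals, each of length at most $t\ell$, on each of which the variation of
$g^{(r-1)}$ is $\ll t\kappa\ell^{3-r}$. An interval of length at most $1/2$ carries at most one
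lattice point. Group the others according to the power of two $L$, $1\le L<2t\ell$, for which their
length lies in $(L/2,L]$. Let $m_L$ be the number of intervals in the group, and put
$a=\max(1,Lt^{r/2-1})\le L$.

On an interval of this group, $g$ differs from its Taylor polynomial of degree $r-1$ at the left
endpoint by
\[
\ll t\kappa\ell^{3-r}L^{r-1}\ll\kappa L^2t^{r-2}\le\kappa a^2 .
\]
The cubic coefficient $\beta$ of this polynomial is $0$ if $r=3$. If $r=4$ it satisfies
$|\beta|L^2\ll\kappa L^2/\ell\ll\kappa Lt\le\kappa a$. By Lemma~\ref{l:arc} the interval carries
$\ll(\log N)^2B(a,b,\sigma)$ lattice points, where $b=\kappa L^2\ll Nt^2\le1$ and $\sigma$ is the value
of $g'$ at the left endpoint.

The slopes $\sigma$ within the group have mutual distances $\gg\kappa L$ and lie in an interval of
length $\ll\kappa\ell$. By Lemma~\ref{l:turn}(ii), the sum of $B(a,b,\sigma)$ over the group is
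\[
\ll m_L+L\log2a+\kappa\ell La .
\]
Now sum over $L$. The first terms add up to $O(1/t)$. The second terms add up to $O(1/t)$ as well,
because $a\ll1$ when $r=4$, and $Nt\log N\ll1/t$ when $r=3$. By (\ref{eq:t}), the third terms add up
to
\[
\ll\kappa\ell^2t+\kappa\ell^3t^{1+r/2}\ll Nt+N^2t^{1+r/2}\ll1/t .
\]
This proves the proposition. \done

\section{Proof of Theorems~\ref{th:unif} and~\ref{th:near}}

We begin with Theorem~\ref{th:unif}. A monotone derivative is continuous, so $f\in C^{r-1}$. We may
assume that the domain is compact. If $r=4$, then $f'''$ changes sign at most once. So in both cases,
after cutting the domain into at most two parts, we may assume that $f''$ is monotone.

Three lattice points on the graph, with abscissae $x_1<x_2<x_3$, are not collinear. Twice the area of
their triangle is therefore a positive integer, and it equals
\[
\tfrac12(x_2-x_1)(x_3-x_1)(x_3-x_2)f''(x)
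\]
for some $x\in(x_1,x_3)$. Hence the interval where $f''<N^{-3}$ carries at most two lattice points.
The interval where $f''>CN$ has length less than $1$ if $C$ is a large constant. The rest of the
domain splits into $O(\log N)$ intervals $J$, on each of which $\kappa\le f''\le2\kappa$ for some
$\kappa>0$.

For $r=3$, Proposition~\ref{p:regular} applies to each $J$. Let $r=4$. As $f'''$ is monotone and
$f''$ varies by at most $\kappa$ on $J$, we have $|f'''(x)|\le\kappa/d(x)$, where $d(x)$ is the distance
from $x$ to the ends of $J$. Apart from two pieces of length $O(1)$, the interval $J$ is the union of
$O(\log N)$ intervals on each of which $d(x)$ is at least the length $\ell$ of that interval. There
the variation of $f'''$ is at most $2\kappa/\ell$, and Proposition~\ref{p:regular} applies again.
This proves Theorem~\ref{th:unif}. \done

In Theorem~\ref{th:near} we may assume $\delta\ge1/N$. Put
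\[
a=(N\delta)^{1/2},\qquad L=(N/\delta)^{1/4}.
\]
Then $1\le a\le L\le N^{1/2}$. On an interval of length at most $L$, the function $Nf(x/N)$ differs
from its cubic Taylor polynomial by $O(L^4/N^3)=O(\delta)$. The coefficients of that polynomial satisfy
$\kappa\asymp1/N$ and $|\beta|L^2\ll1/N\ll\kappa a$, and we have $\delta\asymp\kappa a^2$. By
Lemma~\ref{l:arc}, the interval carries $\ll(\log N)^2B(a,L^2/N,\sigma)$ of our points, $\sigma$ being
the slope at its left endpoint. For $\delta=1/N$ we have $B(1,1,\sigma)\le9$, which gives the second
assertion.

For the first, cut $[0,N]$ into $O(N/L)$ equal intervals of length between $L/2$ and $L$.
Lemma~\ref{l:turn}(ii), with $\gamma=L/N$ and $R\ll1$, bounds the sum of the numbers
$B(a,L^2/N,\sigma)$ by $O(N/L+L\log N+La)$. Since $N/L=La=N^{3/4}\delta^{1/4}$, the theorem
follows. \done

\section{Proof of Theorem~\ref{th:main}}\label{sec:main}

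What remains is to deal with the zeros of the curvature, which may form a complicated set. Let
$r\in\{3,4\}$. We cut $\Gamma$ into finitely many pieces and use the symmetries of $\Z^2$. It is then
enough to count the lattice points on the graph of $g(x)=Nf(x/N)$, where $f$ is strictly convex and of
class $C^r$ on a compact interval $J$. Constants may depend on $f$, and we may take $N$ large.

Suppose $r=4$ and $f''(s_0)=0\ne f'''(s_0)$ at an endpoint $s_0$ of $J$. Then
$f''(s)\asymp|s-s_0|$ in a fixed neighbourhood of $s_0$. On the corresponding part of the graph,
consider a range $\ell\le|x-Ns_0|\le2\ell$. There $g''\asymp\kappa:=\ell/N^2$, and the variation of
$g'''$ is $\ll\ell/N^3\ll\kappa/\ell$. By Proposition~\ref{p:regular}, summed over dyadic $\ell\ge1$,
this part of the graph has $\ll N^{1/2}(\log N)^3$ lattice points, and we discard it.

So when $r=4$ we may assume that at each endpoint either $f''>0$ or $f''=f'''=0$. Then $f''$ extends to
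a non-negative function on $\R$ with Lipschitz derivative. Hence $f''(s)+f'''(s)u+Cu^2\ge0$ for all
$s\in J$ and $u\in\R$, which gives the familiar inequality
\begin{equation}\label{eq:glaeser}
|f'''|\ll\sqrt{f''}\quad\mbox{on $J$}\qquad(r=4).
\end{equation}

The next claim says that few rational slopes occur where the curvature is small. For $\lambda>0$ let
$\Sigma_\lambda=\{f'(s):s\in J,\ f''(s)\le\lambda\}$.

\begin{cl}\label{cl:slopes}
For $V\ge1$, the number of rationals with denominator at most $V$ that lie within $O(V^{-2})$ of
$\Sigma_\lambda$ is $\ll V+\lambda V^2$.
\end{cl}

\proof Cut $J$ into $O(V)$ intervals of length at most $1/V$. If one of them contains a point where
$f''\le\lambda$, then $f''\ll\lambda+1/V$ throughout it, because $f''$ is Lipschitz. So $f'$ maps it onto
an interval of length $\ll\lambda/V+V^{-2}$. Our rationals are at least $V^{-2}$ apart, so
$O(1+\lambda V)$ of them lie within $O(V^{-2})$ of this image. \done

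Put $t=N^{-4/(r+4)}$ and $L=Nt$. Then (\ref{eq:t}) holds, and $L\le1/t$. Cut $J$ into $O(1/t)$ equal
intervals $I$ of length between $t/2$ and $t$, and let $s_I$ be the left endpoint of $I$. Call $I$
{\sl flat} if $f''(s_I)\le C_0t^{r-2}$, and {\sl curved} otherwise. On $I$, the function $f''$ differs
from $f''(s_I)$ by $O(t)$ if $r=3$, and, by (\ref{eq:glaeser}), by $O(t\sqrt{f''(s_I)}+t^2)$ if $r=4$.
So we can fix $C_0\ge1$ such that $f''\asymp f''(s_I)$ on curved intervals. On flat intervals
$f''\ll t^{r-2}$.

\smallskip
{\bf Case 1: flat intervals.} Join consecutive lattice points of the graph over $NI$ by chords, and do
this for every flat $I$. By strict convexity all these chords have different slopes. Each slope is a
rational with denominator at most $L$. By the mean value theorem it belongs to $\Sigma_\lambda$, for a
fixed $\lambda\ll t^{r-2}$. By Claim~\ref{cl:slopes}, the flat intervals carry
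\[
\ll1/t+L+t^{r-2}L^2\ll1/t
\]
lattice points in all. Here we used $t^{r-2}L^2=N^2t^r=t^{r/2-2}$.

\smallskip
{\bf Case 2: curved intervals.} Group them according to the power of two $\lambda$ with
$\lambda/2<f''(s_I)\le\lambda$. We have $t^{r-2}\le\lambda\ll1$, so there are $O(\log N)$ groups. Fix
one, and put
\[
a=\max\big(1,Nt^{r/2}\lambda^{-1/2}\big),\qquad b=\lambda L^2/N .
\]
Since $Nt^{r/2}\ge1$, we have $a\asymp Nt^{r/2}\lambda^{-1/2}$. Also $a\le L$, and (\ref{eq:t}) gives
\begin{equation}\label{eq:ab}
b\ll1,\qquad ab\asymp\lambda^{1/2}\ll1,\qquad\lambda aL\asymp\lambda^{1/2}/t\ll1/t .
\end{equation}

On $NI$, expand $g$ to degree $r-1$ at $Ns_I$. The quadratic coefficient is $\kappa\asymp\lambda/N$, and
the remainder is $\ll Nt^r\asymp\kappa a^2$. For $r=4$, by (\ref{eq:glaeser}), the cubic coefficient
satisfies $|\beta|L^2\ll\lambda^{1/2}t^2\asymp\kappa a$. So Lemma~\ref{l:arc} bounds the number of lattice
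points over $NI$ by $O((\log N)^2B(a,b,\sigma_I))$, where $\sigma_I=f'(s_I)\in\Sigma_\lambda$.

We sum $B(a,b,\sigma_I)$ over the group. Vectors $(k,l)$ with $k=0$ contribute $O(1/t)$. Write any
other vector that is counted as $m(k_0,l_0)$, with $1\le m\le a$ and $(k_0,l_0)$ primitive. Let $V$ be the
power of two with $V/2<|k_0|\le V$, so that $V\le2a$. For some $I$ we have, by (\ref{eq:ab}),
\[
\Big|\frac{l_0}{k_0}-\sigma_I\Big|\le\frac b{|k_0|}\ll\frac1{aV}\ll V^{-2}.
\]
By Claim~\ref{cl:slopes} there are $\ll V+\lambda V^2$ choices of $(k_0,l_0)$. The slopes $\sigma_I$ in the
group have mutual distances $\gg\lambda t=b/L$. So by Lemma~\ref{l:turn}(i) the vector is counted
$\ll L/(mV)$ times. Summing over $m$ and $V$, and using (\ref{eq:ab}) once more, we find
\[
\sum_IB(a,b,\sigma_I)\ll\frac1t+L\log N\sum_V(1+\lambda V)
\ll\frac1t+L(\log N)^2+\lambda aL\log N\ll\frac{(\log N)^2}t .
\]
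Thus each group carries $\ll t^{-1}(\log N)^4$ lattice points, and all the groups together carry
$\ll t^{-1}(\log N)^5$. \done

\section{Proof of Theorem~\ref{th:sqf}}\label{sec:sqf}

We may take $N$ large. Put $t=N^{-2/11}$, so that $h/N\le t^4$, and let
\[
S(M)=\{(x,y)\in\Z^2:\ M<x\le2M,\ N<x^2y\le N+h\}.
\]

\begin{prop}\label{p:sqf}
If $t^{-1}\le M\le t^{-3}$, then $|S(M)|\ll t^{-1}(\log N)^3$.
\end{prop}

The theorem follows from this at once. Indeed, the number of squarefree integers in $(N,N+h]$ is the
sum over $x\ge1$ of $\mu(x)$ times the number of multiples of $x^2$ in that interval. The terms with
$x\le1/t$ give $6h/\pi^2+O(ht+1/t)$, and $ht\le1/t$. The other non-zero terms have
$1/t<x\le\sqrt{2N}<t^{-3}$, and they are covered by $O(\log N)$ sets $S(M)$.

To prove the proposition we apply Lemma~\ref{l:key} with weights that depend on $M$. The small
polynomials come from the following list. Identities of this kind were introduced into the problem by
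Halberstam and Roth~\cite{hr}.
\begin{align*}
P_0&=U-1,\\
P_1&=4U^3-15U^2+20U-10+V,\\
P_2&=3U^2-8U+6-V,\\
P_3&=27U^3-115U^2+174U-90-(25U-33)V-4V^2,\\
P_4&=243U^4-1424U^3+3276U^2-3456U+1404\\
&\qquad-(354U^2-1008U+756)V-(96U-171)V^2-16V^3,\\
P_5&=2U-3+V,\\
P_6&=8U-15+10V-3V^2 .
\end{align*}
Let $p_j$ and $q_j$ be the degrees of $P_j$ in $U$ and in $V$. The numbers $n_j$ and $\alpha_j=n_j/p_j$
are given by the table
\[
\begin{array}{c|ccccccc}
j&0&1&2&3&4&5&6\\\hline
p_j&1&3&2&3&4&1&1\\
q_j&0&1&1&2&3&1&2\\
n_j&1&4&3&5&7&2&3\\
\alpha_j&1&4/3&3/2&5/3&7/4&2&3
\end{array}
\]
The following claim is a direct computation, carried out in the Appendix.

\begin{cl}\label{cl:poly}
(i) If $|U-1|\le t$ and $|U^2V-1|\le t^4$, then $P_j(U,V)=O(t^{n_j})$ for $0\le j\le6$.

(ii) Let $1\le j\le6$, and give $U$ the weight $q_j$ and $V$ the weight $p_j$. Then the top form of
$P_j$ is a combination of $U^{p_j}$ and $V^{q_j}$ with both coefficients non-zero. The top form of
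$P_{j-1}$ is a non-zero multiple of $U^{p_{j-1}}$.
\end{cl}

\noindent{\bf Proof of Proposition~\ref{p:sqf}.} Write $M=t^{-\nu}$ and $T=N/M^2=t^{2\nu-11/2}$. Choose
$j\in\{1,\dots,6\}$ with $\alpha_{j-1}\le\nu\le\alpha_j$. Abbreviate
\[
p=p_j,\quad q=q_j,\quad n=n_j,\quad e=p_{j-1},\quad\alpha=\alpha_{j-1},
\]
and put
\[
a=(Mt^\alpha)^p,\qquad b=T^qt^n,\qquad R=T^q/M^p .
\]
We claim that
\begin{equation}\label{eq:four}
a\ge1,\qquad b\le R,\qquad Rta\le b,\qquad ab\le1 .
\end{equation}
The first two inequalities say that $\nu\ge\alpha_{j-1}$ and $\nu\le\alpha_j$. The third says that
$n\le p\alpha+1$. The fourth says that
\[
E:=p(\nu-\alpha)+q\big(\tfrac{11}2-2\nu\big)-n\le0 .
\]
The last two conditions can be read off from the following table.
\[
\begin{array}{c|cccccc}
j&1&2&3&4&5&6\\\hline
\rule{0pt}{14pt}\nu&[1,\frac43]&[\frac43,\frac32]&[\frac32,\frac53]&[\frac53,\frac74]&[\frac74,2]&[2,3]\\[3pt]
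p\alpha+1-n&0&\frac23&\frac12&\frac23&\frac34&0\\[3pt]
E&\nu-\frac32&-\frac16&\frac32-\nu&\frac{17}6-2\nu&\frac74-\nu&6-3\nu
\end{array}
\]
In particular $b\le1$.

Cover $(M,2M]$ by $O(1/t)$ intervals $[x_0,(1+t)x_0]$, where $x_0=M(1+t)^i$. Fix one of them, and put
$y_0=N/x_0^2\asymp T$, $U=x/x_0$ and $V=y/y_0$. The points of $S(M)$ over this interval satisfy
$|U-1|\le t$ and $|U^2V-1|\le t^4$.

By Claim~\ref{cl:poly}, a constant multiple of $y_0^qP_j(U,V)$ has top form $y^q-cx^p$, and it is
$O(b)$ at these points. Here $c$ is a fixed non-zero multiple of $y_0^q/x_0^p=N^qx_0^{-p-2q}$. In the same
way, a constant multiple of $\big(x_0^eP_{j-1}(U,V)\big)^p$ has top form $(x^p)^e$, and it is $O(a^e)$ at
these points. After dividing the two polynomials by $Cb$ and $(Ca)^e$, for a large constant $C$, we can
apply Lemma~\ref{l:key} with
\[
\varphi_1(k,l)=\frac k{Ca},\qquad\varphi_2(k,l)=\frac{l-ck}{Cb},\qquad X=N^{O(1)} .
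\]
So the interval carries $\ll(\log N)^2B(a,b,c)$ points of $S(M)$.

As $x_0$ varies, the numbers $c$ have mutual distances $\gg Rt$ and lie in an interval of length $O(R)$.
By (\ref{eq:four}), Lemma~\ref{l:turn}(ii) applies with $\gamma=Rt$ and gives
\[
\sum_{x_0}B(a,b,c)\ll\frac1t+\frac b{Rt}\,(\log N+Ra)\ll\frac{\log N}t .
\]
This proves the proposition. \done

\section{An example}

Let $\Gamma$ be the arc $y=x^2$, $0\le x\le1$, and let $N=m^2$. Then $N\Gamma$ contains the $m+1$ lattice
points $(mj,j^2)$, $0\le j\le m$. So the exponent $1/2$ cannot be lowered in Theorem~\ref{th:main}, nor in
Theorem~\ref{th:unif} with $r=4$, nor in the first term of Theorem~\ref{th:near}. The abscissae of these
points are $N^{1/2}$ apart. Hence the length $N^{1/2}$ in the last assertion of Theorem~\ref{th:near}
cannot be replaced by a larger power of $N$ either. For arcs of class $C^3$, the example and
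Theorem~\ref{th:main} place the best exponent in $[1/2,4/7]$.

\section{Appendix}

We prove Claim~\ref{cl:poly}. Part (ii) is read off from the list of polynomials. For part (i), the case
$j=0$ is trivial. For the others, write $V=U^{-2}(1+Z)$ with $|Z|\le t^4$. Then
\[
P_j(U,V)=P_j(U,U^{-2})+Z\,Q_j(U)+O(t^8),\qquad\mbox{where}\quad
Q_j(U)=U^{-2}\,\frac{\partial P_j}{\partial V}(U,U^{-2}).
\]
Multiplying out, one checks that
\begin{align*}
U^2P_1(U,U^{-2})&=(U-1)^4(4U+1),\\
U^2P_2(U,U^{-2})&=(U-1)^3(3U+1),\\
U^4P_3(U,U^{-2})&=(U-1)^5(27U^2+20U+4),\\
U^6P_4(U,U^{-2})&=(U-1)^7(243U^3+277U^2+112U+16),\\
U^2P_5(U,U^{-2})&=(U-1)^2(2U+1),\\
U^4P_6(U,U^{-2})&=(U-1)^3(8U^2+9U+3).
\end{align*}
This settles the cases with $n_j\le4$. For $j=3$ and $j=4$ we also have
\begin{align*}
U^4Q_3(U)&=-(U-1)(25U^2-8U-8),\\
U^6Q_4(U)&=-6(U-1)^3(59U^3+9U^2-24U-8),
\end{align*}
so that $ZQ_3=O(t^5)$ and $ZQ_4=O(t^7)$. \done

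\end{document}
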